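\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\aleq}{\lesssim}

\title{Sharp well-posedness and instability\\ for half-wave maps in the plane\\ via a double commutator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In high dimensions, half-wave maps into the sphere obey the same critical small data theory as wave maps. We show that this is false in dimension two. Data that are arbitrarily small in any given Sobolev space can produce smooth solutions whose critical norm becomes arbitrarily large. For generic data, the solution either blows up or has unbounded critical norm.

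We also find the exact threshold for the Cauchy problem in the plane. It is locally well-posed in $H^s$ for $s\ge \frac54$, and there is norm inflation for $\frac12<s<\frac54$, although scaling predicts the threshold $s=1$.

Both results come from one structure. In stereographic coordinates the equation is semilinear, and its nonlinearity is a double commutator that extends the Da~Lio--Rivi\`ere three-term commutator.
\end{abstract}

\tableofcontents

\section{Introduction: half-wave maps in the plane}

In this work we determine how much the cancellation in commutators of $D:=(-\Delta)^{1/2}$ can achieve for the half-wave maps equation
\begin{equation}\label{eq:hwm}
\partial_t u=u\wedge Du,\qquad u:[0,T]\times\R^n\to\Sp^2 .
\end{equation}
The stationary solutions are the half-harmonic maps. Their regularity theory rests on the three-term commutator of Da~Lio and Rivi\`ere \cite{DR}, one of the commutators that Lenzmann and Schikorra treat by harmonic extension in \cite{LS}. The evolution \eqref{eq:hwm} appears in \cite{ZS,LS2,KrS}. It conserves the $\dot H^{1/2}$-norm, and its scaling preserves the $\dot H^{n/2}$-norm.

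Krieger and Sire \cite{KrS} rewrote \eqref{eq:hwm} as the wave maps equation plus commutator terms. For $n\ge5$ they proved that data which are small in the critical Besov space $\dot B^{n/2}_{2,1}$ give global solutions that stay small. This was extended to $n=4$ by Kiesenhofer and Krieger \cite{KK}, and to $n=3$, under angular regularity assumptions, by Marsden \cite{Ma}. For wave maps the small data theory also holds for $n=2$, by the work of Tataru \cite{Tat} and Tao \cite{Tao}. To our knowledge this case has remained open for half-wave maps. We show that there the theory breaks down.

From now on $n=2$, unless stated otherwise. Let $e=(0,0,1)$, and let $H^s_e$ be the complete metric space of maps $u:\R^2\to\Sp^2$ with $u-e\in H^s$. We call $u$ \emph{smooth} if $u-e$ lies in every $H^m$, with smooth dependence on time in the case of a solution.

\begin{theorem}[Instability of constant maps]\label{th:instab}
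Let $k\in\mathbb N$, $s>\frac12$ and $\eps>0$. There is a smooth solution of \eqref{eq:hwm} on an interval $[0,T]$, with $u(0)=e$ outside a compact set, such that
\[
\|u(0)-e\|_{H^k}<\eps,\qquad \sup_{[0,T]\times\R^2}|u-e|<\eps,\qquad \|u(T)\|_{\dot H^s}>\frac1\eps .
\]
\end{theorem}

Taking $s=1$, we see that no smallness assumption in any Sobolev space controls the critical norms $\dot H^1$ or $\dot B^1_{2,1}$ of the solution. The range $s>\frac12$ is optimal, since energy is conserved.

\begin{theorem}[The threshold $\frac54$]\label{th:threshold}
\leavevmode
\begin{itemize}
\item[(i)] Let $s\ge\frac54$ and $\rho>0$. There is $T=T(s,\rho)>0$ such that each smooth $u_0$ with $\|u_0-e\|_{H^s}<\rho$ has a unique smooth solution on $[0,T]$. The solution map extends uniquely to a Lipschitz map from this ball of $H^s_e$ into $C([0,T];H^s_e)$, and its values solve \eqref{eq:hwm}.
\item[(ii)] Let $\frac12<s<\frac54$ and $\eps>0$. There is a smooth solution on an interval $[0,T]$ with
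\[
T<\eps,\qquad \|u(0)-e\|_{H^s}<\eps,\qquad \|u(T)\|_{\dot H^s}>\frac1\eps .
\]
\end{itemize}
\end{theorem}

Growth of norms is also the typical behavior.

\begin{corollary}[Generic growth]\label{co:generic}
Let $k\ge3$ be an integer and $\frac12<s\le k$. The data whose solution exists for all $t\ge0$ and is bounded in $\dot H^s$ form a meagre subset of $H^k_e$. In particular, for generic data the $H^k$-norm is unbounded on the maximal interval of existence.
\end{corollary}

The starting point is an algebraic identity, which we prove right away. Define the double commutator
\begin{equation}\label{eq:T}
\T(f_1,f_2,g):=-[[D,f_1],f_2]g=f_1D(f_2g)+f_2D(f_1g)-D(f_1f_2g)-f_1f_2Dg .
\end{equation}
The singular integral formula for $D$ on $\R^n$ gives
\begin{equation}\label{eq:Tkernel}
\T(f_1,f_2,g)(x)=c_n\int_{\R^n}\frac{(f_1(x)-f_1(y))(f_2(x)-f_2(y))}{|x-y|^{n+1}}\,g(y)\,dy,
\end{equation}
where $c_1=\frac1\pi$ and $c_2=\frac1{2\pi}$. Up to its sign, the three-term commutator is the special case
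\[
\Gamma(f_1,f_2):=\T(f_1,f_2,1)=f_1Df_2+f_2Df_1-D(f_1f_2).
\]

\begin{proposition}\label{pr:stereo}
Let $w\in C^1([0,T];H^2(\R^2,\mathbb C))$, and define $u$ by
\begin{equation}\label{eq:stereo}
u_1+iu_2=\frac{2w}{1+|w|^2},\qquad u_3=\frac{1-|w|^2}{1+|w|^2}.
\end{equation}
Then $u$ solves \eqref{eq:hwm} if and only if
\begin{equation}\label{eq:w}
\partial_t w=iDw+i\,\T\Big(w,w,\frac{\bar w}{1+|w|^2}\Big).
\end{equation}
\end{proposition}

\begin{proof}
For $h\in\R^3$ write $h'=h_1+ih_2$. We have $w=u'/(1+u_3)$. The differential of this chart sends a tangent vector $X$ to $(X'-wX_3)/(1+u_3)$, and it is injective. For $X=u\wedge h$ we have $X'=i(u_3h'-u'h_3)$ and $X_3=\operatorname{Im}(\overline{u'}h')$. Inserting \eqref{eq:stereo}, we find that the image of $u\wedge h$ is
\[
\tfrac i2\big(h'-2wh_3-w^2\overline{h'}\big).
\]
Now take $h=Du$. With $g=\bar w/(1+|w|^2)$ we have $u'=2w-2w^2g$, $u_3=1-2wg$ and $\overline{u'}=2g$. So \eqref{eq:hwm} is equivalent to
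\[
\partial_tw=i\big(Dw-D(w^2g)+2wD(wg)-w^2Dg\big),
\]
which is \eqref{eq:w}.
\end{proof}

The nonlinearity in \eqref{eq:w} loses no derivatives, although \eqref{eq:hwm} is quasilinear. On the other hand, its cubic part does not vanish on waves that travel in a common direction. In the plane such waves disperse slowly enough for their interaction to move energy to much higher frequencies. We follow this transfer with an explicit solution.

\subsection*{Outline of the paper}
\begin{itemize}
\item Section~\ref{s:comm}: Two estimates for the double commutator.
\item Section~\ref{s:soliton}: An explicit solution of the equation for parallel waves.
\item Section~\ref{s:inflation}: The proofs of Theorem~\ref{th:instab} and Theorem~\ref{th:threshold}(ii).
\item Section~\ref{s:lwp}: The proof of Theorem~\ref{th:threshold}(i).
\item Section~\ref{s:generic}: The proof of Corollary~\ref{co:generic}.
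\end{itemize}
The known results that we use without proof are stated in Section~\ref{s:tools}.

\subsection*{On growth of Sobolev norms}
Theorem~\ref{th:instab} has the form of the theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} for the cubic Schr\"odinger equation on the torus. The algebra in Section~\ref{s:soliton} is modelled on the use of Hankel operators for the cubic Szeg\H o equation by G\'erard and Grellier \cite{GG} and Pocovnicu \cite{Po}, and on the explicit formula of G\'erard and Lenzmann \cite{GL} for rational half-wave maps on the line. That two solitons with nearly equal speeds can produce large transient growth was shown for the cubic half-wave equation in \cite{GLPR}.

To obtain ill-posedness from a small dispersion limit and scaling is the method of Christ, Colliander and Tao \cite{CCT}. Concentration along a light ray as an obstruction above the scaling exponent goes back to Lindblad \cite{Li}. The Baire argument in Section~\ref{s:generic} follows Hani \cite{Ha}.

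\subsection*{Comparison to wave maps}
Wave maps on $\R^{1+2}$ are locally well-posed for all $s>1$, see \cite{KSe}. For Theorem~\ref{th:threshold}(i) we follow \cite{KrS} in passing to a second order equation and back, and we handle the wave maps part with the estimates of \cite{KSe}. The new ingredient is a bound for the remaining terms that costs only half a derivative in $L^\infty$ on two factors. Theorem~\ref{th:threshold}(ii) shows that these terms cannot be treated as a perturbation below $s=\frac54$.

\subsection*{Limits of our method}
We do not decide whether smooth solutions can become singular in finite time. What we rule out is the a priori bound on which the small data theory is built. We also do not know which of the two alternatives, blow-up or unbounded growth in infinite time, occurs in Corollary~\ref{co:generic}. In dimension $n$ the scaling in Section~\ref{s:inflation} leads to the exponent $\frac{n+3}4$, which exceeds $\frac n2$ only for $n<3$.

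\section{The double commutator}\label{s:comm}

For $0\le\eta\le1$ let $D_\eta$ be the Fourier multiplier with symbol
\[
|\xi|_\eta:=(\xi_1^2+\eta^2\xi_2^2)^{1/2},
\]
and define $\T_\eta$ by \eqref{eq:T} with $D_\eta$ in place of $D$. Thus $\T_1=\T$, and $\T_0$ is the one-dimensional double commutator acting in the first variable.

\begin{lemma}\label{la:sobolev}
For $k\ge3$ we have, uniformly in $\eta\in[0,1]$,
\begin{equation}\label{eq:tame}
\|\T_\eta(f_1,f_2,f_3)\|_{H^k}\aleq\sum_{j=1}^3\|f_j\|_{H^k}\prod_{l\ne j}\|f_l\|_{H^3}.
\end{equation}
For fixed $f_j\in H^k$, $\T_\eta(f_1,f_2,f_3)\to\T_0(f_1,f_2,f_3)$ in $H^k$ as $\eta\to0$.
\end{lemma}

\begin{proof}
The operator $\T_\eta$ is a trilinear multiplier with symbol
\[
m_\eta(\alpha,\beta,\gamma)=|\alpha+\gamma|_\eta+|\beta+\gamma|_\eta-|\alpha+\beta+\gamma|_\eta-|\gamma|_\eta .
\]
The triangle inequality gives $|m_\eta|\le2\min\{|\alpha|,|\beta|\}$. Hence
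\[
\langle\alpha+\beta+\gamma\rangle^k|m_\eta|\aleq\langle\alpha\rangle^k\langle\beta\rangle+\langle\alpha\rangle\langle\beta\rangle^k+\langle\alpha\rangle\langle\gamma\rangle^k .
\]
Since $\|\langle\xi\rangle\hat f\|_{L^1(\R^2)}\aleq\|f\|_{H^3}$, Young's inequality yields \eqref{eq:tame}. The last claim follows by dominated convergence.
\end{proof}

In the second estimate most of the derivative falls on the lower frequency. Set
\[
\omega(N,N'):=\min\{N,N'\}^{3/4}\max\{N,N'\}^{1/4}.
\]

\begin{lemma}\label{la:dyadic}
Let $\hat f_j$ be supported in $\{|\xi|\aleq N_j\}$ for $j=1,2$. If $p,p_1,p_2,p_3\in[1,\infty]$ and $\frac1p=\frac1{p_1}+\frac1{p_2}+\frac1{p_3}$, then
\[
\|\T(f_1,f_2,g)\|_{L^p}\aleq\omega(N_1,N_2)\,\|f_1\|_{L^{p_1}}\|f_2\|_{L^{p_2}}\|g\|_{L^{p_3}} .
\]
Moreover, $\|Df_1\|_{L^{p_1}}\aleq N_1\|f_1\|_{L^{p_1}}$.
\end{lemma}

\begin{proof}
By Bernstein's inequality, $\|f_j-f_j(\cdot-z)\|_{L^{p_j}}\aleq\min\{1,N_j|z|\}\|f_j\|_{L^{p_j}}$. We use this in \eqref{eq:Tkernel}, together with the inequalities of Minkowski and H\"older. If $N_1\le N_2$, say, the resulting factor is
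\[
\int_{\R^2}\min\{1,N_1|z|\}\min\{1,N_2|z|\}\frac{dz}{|z|^3}\aleq N_1\Big(1+\log\frac{N_2}{N_1}\Big)\aleq\omega(N_1,N_2).
\]
The last claim follows in the same way from the formula for $D$ in terms of second differences.
\end{proof}

\section{A two-soliton for parallel waves}\label{s:soliton}

Small waves that travel in a common direction will be described by the equation
\begin{equation}\label{eq:limit}
\partial_\tau\varphi=i\,\T(\varphi,\varphi,\bar\varphi)=\frac i\pi\int_\R\Big(\frac{\varphi(x)-\varphi(y)}{x-y}\Big)^2\,\overline{\varphi(y)}\,dy,\qquad x\in\R .
\end{equation}

\begin{proposition}\label{pr:soliton}
For each $\delta\in(0,\frac12]$ there is a solution $\varphi_\delta$ of \eqref{eq:limit} that lies in $C^\infty(\R;H^k(\R))$ for all $k$ and has Fourier support in $[0,\infty)$. For all $k$ and all $s>0$,
\[
\sup_{0<\delta\le1/2}\|\varphi_\delta(0)\|_{H^k}<\infty,\qquad\liminf_{\tau\to\infty}\|\varphi_\delta(\tau)\|_{\dot H^s}\ge c(s)\,\delta^{1-2s},
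\]
where $c(s)>0$.
\end{proposition}

\begin{proof}
For the moment we also allow $\delta=0$. Let $\mu_1=1$, $\mu_2=-(1-\delta)$, and
\[
b=\begin{pmatrix}1\\ \delta\end{pmatrix},\qquad
\mu=\begin{pmatrix}\mu_1&0\\0&\mu_2\end{pmatrix},\qquad
M=M(\tau)=\begin{pmatrix}-i&2i(1-\delta)\\-2i&-i\delta^2\end{pmatrix}+\frac\tau2\,\mu^2 .
\]
By inspection,
\begin{equation}\label{eq:M}
\mu M=M^T\mu,\qquad M-M^*=-2i\,bb^T .
\end{equation}

We first check that the eigenvalues of $M$ have negative imaginary part. If $Mv=\lambda v$, then $|v|^2\operatorname{Im}\lambda=-|b^Tv|^2$. So it suffices to show that $(\delta,-1)^T$ is not an eigenvector with a real eigenvalue. For $\delta=0$ this holds because $M_{12}\ne0$. For $\delta>0$ the second row would give $\operatorname{Im}\lambda=2\delta-\delta^2\ne0$.

Define
\[
E(x)=\begin{pmatrix}E_1(x)\\E_2(x)\end{pmatrix}:=(x-M)^{-1}b,\qquad\varphi(x)=\varphi_\delta(\tau,x):=b^T\mu E(x).
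\]
These rational functions vanish at infinity and have their poles in the open lower half-plane. So they have Fourier support in $[0,\infty)$, and they depend smoothly on $(\tau,\delta)\in\R\times[0,\frac12]$ with values in each $H^k$. In particular $\varphi_\delta(0)$ is bounded in $H^k$, uniformly in $\delta$.

By the first relation in \eqref{eq:M}, $b^T\mu(x-M)^{-1}=E(x)^T\mu$. The resolvent identity therefore gives
\begin{equation}\label{eq:quotient}
\frac{\varphi(x)-\varphi(y)}{x-y}=-\sum_{j=1}^2\mu_jE_j(x)E_j(y),\qquad
\partial_\tau\varphi=\frac12\sum_{j=1}^2\mu_j^3E_j^2 .
\end{equation}
By the second relation, $EE^*=\frac i2\big((x-M)^{-1}-(x-M^*)^{-1}\big)$ for real $x$. The principal value integrals of the two resolvents over $\R$ are $-i\pi I$ and $i\pi I$. Hence
\begin{equation}\label{eq:orth}
\int_\R EE^*\,dx=\pi I .
\end{equation}

Let $\operatorname{Im}x>0$. We multiply the first identity in \eqref{eq:quotient} by $\overline{E_l(y)}$ and integrate over $y\in\R$. The function $\overline{E_l}$ extends holomorphically to the lower half-plane, so $\int_\R\overline{E_l(y)}(x-y)^{-1}dy=0$. With \eqref{eq:orth} we obtain
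\[
\int_\R\frac{\varphi(y)\overline{E_l(y)}}{y-x}\,dy=-\pi\mu_lE_l(x).
\]
This says that $\Pi_+(\varphi\overline{E_l})=\frac i2\mu_lE_l$, where $\Pi_+$ is the orthogonal projection onto positive frequencies. Taking the scalar product with $E_j$ and conjugating, we get
\[
\int_\R EE^T\,\bar\varphi\,dy=-\frac{i\pi}2\,\mu .
\]
Together with \eqref{eq:quotient}, this shows that the right-hand side of \eqref{eq:limit} equals
\[
\frac i\pi\sum_{j,l}\mu_j\mu_lE_j(x)E_l(x)\int_\R E_jE_l\,\bar\varphi\,dy=\frac12\sum_j\mu_j^3E_j(x)^2=\partial_\tau\varphi .
\]

Finally let $\delta>0$, and put $x=z+\frac\tau2\mu_2^2$ with $z\in\R$ fixed. Since $\mu_2^2<1$, the upper left entry of $x-M$ tends to infinity as $\tau\to\infty$, while the other entries are constant. Thus $(x-M)^{-1}\to\operatorname{diag}\big(0,(z+i\delta^2)^{-1}\big)$ and
\[
\varphi_\delta\big(\tau,z+\tfrac\tau2\mu_2^2\big)\to\frac{\mu_2\,\delta^2}{z+i\delta^2}.
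\]
By \eqref{eq:orth} these functions are bounded in $L^2$, so they also converge weakly. The limit has $\dot H^s$-norm $|\mu_2|\,\delta^{1-2s}\|(z+i)^{-1}\|_{\dot H^s}$. Weak lower semicontinuity completes the proof.
\end{proof}

\section{Instability and norm inflation}\label{s:inflation}

We now place the two-soliton on a wave front of amplitude $a$ and length $\eta^{-1}$. The nonlinearity acts on the time scale $a^{-2}$ and dispersion on the time scale $\eta^{-2}$. So dispersion is negligible if $\eta\ll a$.

\begin{proposition}\label{pr:packet}
For each integer $k\ge3$ there is $C_k$ with the following property. Given $s\in(\frac12,k]$ and $L>0$, there are $\tau_*,\kappa,C_*>0$ such that, whenever $0<a<\kappa$ and $0<\eta<\kappa a$, equation \eqref{eq:hwm} has a smooth solution on $[0,T]$, $T=\tau_*a^{-2}$, with
\begin{equation}\label{eq:packet}
\|u(0)-e\|_{H^k}<C_k\frac a{\sqrt\eta},\qquad\sup|u-e|<C_*a,\qquad\|u(T)\|_{\dot H^s}>L\frac a{\sqrt\eta},
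\end{equation}
and with $u(0)=e$ outside a compact set.
\end{proposition}

\begin{proof}
Since $s>\frac12$, Proposition~\ref{pr:soliton} provides $\delta$ and $\tau_*$ with $\|\varphi_\delta(\tau_*)\|_{\dot H^s}>L$. Fix a real function $\chi\in C_c^\infty(\R)$ that equals $1$ on $[0,1]$, and set
\[
V(\tau,y):=\chi(y_2)\,\varphi_\delta\big(\chi(y_2)^2\tau,\,y_1\big).
\]
As \eqref{eq:limit} is cubic, $\partial_\tau V=i\T_0(V,V,\bar V)$. The function $V$ is smooth in $\tau$ with values in every $H^m(\R^2)$, and its Fourier support lies in $\{\xi_1\ge0\}$. Moreover,
\begin{equation}\label{eq:V}
2\|V(0)\|_{H^k}<C_k,\qquad\big\||\partial_1|^sV(\tau_*)\big\|_{L^2}>L,
\end{equation}
where $C_k$ does not depend on $\delta$.

We look for a solution of \eqref{eq:w} of the form
\[
w(t,x)=a\,v(a^2t,\,x_1+t,\,\eta x_2),\qquad v(0)=V(0).
\]
The equation for $v$ is
\begin{equation}\label{eq:v}
\partial_\tau v=i\Lambda v+i\T_\eta(v,v,G_a(v)),\qquad G_a(v):=\frac{\bar v}{1+a^2|v|^2},
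\end{equation}
where $\Lambda$ has the real symbol $\lambda(\xi)=a^{-2}(|\xi|_\eta-\xi_1)$. The group $e^{i\tau\Lambda}$ is unitary on $H^k$. By Lemma~\ref{la:sobolev} and the usual composition estimates, the nonlinearity is Lipschitz on bounded subsets of $H^k$, uniformly in $a,\eta\in(0,1]$.

We claim that, as $a\to0$ and $\eta/a\to0$, the solution $v$ exists on $[0,\tau_*]$ and
\begin{equation}\label{eq:conv}
v\to V\quad\text{in }C([0,\tau_*];H^k).
\end{equation}
Indeed, $V$ satisfies the Duhamel formula for \eqref{eq:v} up to the error
\begin{align*}
&(e^{i\tau\Lambda}-1)V(0)+\int_0^\tau(e^{i(\tau-\sigma)\Lambda}-1)\,\partial_\sigma V\,d\sigma\\
&\qquad+i\int_0^\tau e^{i(\tau-\sigma)\Lambda}\big(\T_\eta(V,V,G_a(V))-\T_0(V,V,\bar V)\big)\,d\sigma .
\end{align*}
For $\xi_1>0$ we have
\[
0\le\lambda(\xi)\le\frac{\eta^2}{a^2}\,\frac{\xi_2^2}{2\xi_1}\to0 .
\]
The multipliers in the first line are bounded by $\min\{2,\tau_*\lambda(\xi)\}$. By dominated convergence the first line tends to zero in $H^k$, uniformly in $\tau$. The second line does so too, by Lemma~\ref{la:sobolev}, dominated convergence in $\sigma$, and the fact that $G_a(V)\to\bar V$ in $H^k$. Now Lemma~\ref{la:stability} gives \eqref{eq:conv}. By \eqref{eq:tame} and Gronwall's inequality, $v$ stays in every $H^m$.

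Let $u$ be the smooth half-wave map given by Proposition~\ref{pr:stereo}, and write
\[
u(t,x)-e=a\,U(a^2t,\,x_1+t,\,\eta x_2).
\]
Then $U_1+iU_2=2\overline{G_a(v)}$ and $U_3=-2a\,vG_a(v)$. So $U\to2(\operatorname{Re}V,\operatorname{Im}V,0)$ in $C([0,\tau_*];H^k)$. Changing variables, we get
\[
\|u(0)-e\|_{H^k}\le\frac a{\sqrt\eta}\|U(0)\|_{H^k},\qquad
\|u(T)\|_{\dot H^s}\ge\frac a{\sqrt\eta}\big\||\partial_1|^sU(\tau_*)\big\|_{L^2}.
\]
In view of \eqref{eq:V} and $H^k\subset L^\infty$, this proves \eqref{eq:packet} if $\kappa$ is small.

Finally, with $a$ and $\eta$ fixed, approximate $V(0)$ in $H^k$ by functions in $C_c^\infty$. By Lemma~\ref{la:stability} the strict inequalities \eqref{eq:packet} persist.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:instab}]
We may assume that $k\ge\max\{3,s\}$. Put $\gamma=\eps/C_k$ and $L=1/(\gamma\eps)$. Apply Proposition~\ref{pr:packet} with $\eta=a^2/\gamma^2$, so that $a/\sqrt\eta=\gamma$. For small $a$ we have $a<\kappa$, $\eta<\kappa a$ and $C_*a<\eps$.
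\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:threshold}(ii)]
Take $k=3$, and $\gamma$ and $L$ as above. Since $s<\frac54$, we can choose $\alpha$ with
\[
\max\{0,2s-2\}<\alpha<\tfrac12 .
\]
For $N\ge1$ set $a=N^{-\alpha}$ and $\eta=\gamma^{-2}a^2N^{2s-2}$. As $N\to\infty$ we have $a\to0$ and $\eta/a=\gamma^{-2}N^{2s-2-\alpha}\to0$. So for large $N$ Proposition~\ref{pr:packet} gives a solution $u$.

The map $u_N(t,x)=u(Nt,Nx)$ solves \eqref{eq:hwm} up to the time $T_N=\tau_*N^{2\alpha-1}$, which tends to zero. Since $N^{s-1}a/\sqrt\eta=\gamma$, we obtain
\[
\|u_N(0)-e\|_{H^s}\le N^{s-1}\|u(0)-e\|_{H^s}<C_3\gamma=\eps,\qquad
\|u_N(T_N)\|_{\dot H^s}>L\gamma=\frac1\eps.\qedhere
\]
\end{proof}

\section{The Krieger--Sire wave system and well-posedness}\label{s:lwp}

We first express the second order form of \eqref{eq:hwm} through $\T$ and $\Gamma$. For $u:\R^2\to\R^3$ put $q=\frac12\sum_j\Gamma(u_j,u_j)$ and
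\begin{equation}\label{eq:R}
R_l(u):=2q\,Du_l-\Gamma(u_l,q)+\sum_{j=1}^3\Big(\T(u_l,u_j,Du_j)-\frac12\T(u_j,u_j,Du_l)\Big),\qquad l=1,2,3.
\end{equation}
This expression does not change if a constant is added to $u$. It is therefore cubic in $u-e$.

\begin{lemma}\label{la:identity}
If $u:\R^2\to\Sp^2$ is smooth, then the vectors
\[
(u\wedge Du)\wedge Du+u\wedge D(u\wedge Du)\qquad\text{and}\qquad\Delta u+R(u)
\]
differ at each point by a multiple of $u$.
\end{lemma}

\begin{proof}
Since $|u|=1$, we have $q=u\cdot Du$. Modulo multiples of $u$,
\[
(u\wedge Du)\wedge Du\equiv q\,Du,\qquad u\wedge(u\wedge D^2u)\equiv\Delta u .
\]
What remains is $u\wedge\big(D(u\wedge Du)-u\wedge D^2u\big)$. Its $l$-th component is
\[
\sum_ju_j[D,u_l]Du_j-\sum_ju_j[D,u_j]Du_l .
\]
By \eqref{eq:T},
\begin{equation}\label{eq:move}
f_2[D,f_1]h-[D,f_1](f_2h)=\T(f_1,f_2,h).
\end{equation}
So the first sum equals $\sum_j\T(u_l,u_j,Du_j)+[D,u_l]q$, and $[D,u_l]q=q\,Du_l-\Gamma(u_l,q)$. For the second sum we note that
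\[
\sum_j\big(u_j[D,u_j]h+[D,u_j](u_jh)\big)=[D,|u|^2]h=0 .
\]
Combined with \eqref{eq:move}, this gives $\sum_ju_j[D,u_j]h=\frac12\sum_j\T(u_j,u_j,h)$. Adding up the terms, we obtain \eqref{eq:R}.
\end{proof}

Let $\Box=\partial_t^2-\Delta$. If $|u|=1$, then $u\cdot\Box u=|\nabla u|^2-|\partial_tu|^2$. Differentiating \eqref{eq:hwm} in time and using Lemma~\ref{la:identity}, we see that every smooth half-wave map solves
\begin{equation}\label{eq:wave}
\begin{cases}
\Box u=(|\nabla u|^2-|\partial_tu|^2)\,u+|u|^2R(u)-(u\cdot R(u))\,u,\\
(u,\partial_tu)(0)=(u_0,\,u_0\wedge Du_0).
\end{cases}
\end{equation}
The converse also holds.

\begin{lemma}\label{la:back}
Let $u_0:\R^2\to\Sp^2$, and let $u$ be a smooth $\R^3$-valued solution of \eqref{eq:wave}. Then $|u|=1$, and $u$ solves \eqref{eq:hwm}.
\end{lemma}

\begin{proof}
The function $\varrho=|u|^2-1$ solves $\Box\varrho=2(|\nabla u|^2-|\partial_tu|^2)\varrho$ with zero data, so it vanishes. Hence $X=\partial_tu-u\wedge Du$ is orthogonal to $u$. By \eqref{eq:wave} and Lemma~\ref{la:identity},
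\[
X\cdot\partial_tX=-X\cdot(X\wedge Du+u\wedge DX)=-X\cdot(u\wedge DX).
\]
The operator $A:h\mapsto u\wedge h$ is skew-adjoint on $L^2$, and $D$ is self-adjoint. By Calder\'on's estimate \eqref{eq:calderon},
\[
\frac d{dt}\|X\|_{L^2}^2=\langle X,[D,A]X\rangle\aleq\|\nabla u\|_{L^\infty}\|X\|_{L^2}^2 .
\]
Since $X(0)=0$, we conclude that $X=0$.
\end{proof}

Let $P_N$, $N=1,2,4,\dots$, be an inhomogeneous Littlewood--Paley decomposition. We write $B$ for the Besov space $B^{1/2}_{\infty,2}$, so that
\[
\|f\|_B^2=\sum_NN\|P_Nf\|_{L^\infty}^2 .
\]

\begin{proposition}\label{pr:trilinear}
Let $s>1$, and let $\mathcal M(f_1,f_2,f_3)$ be any of
\[
\T(f_1,f_2,Df_3),\qquad\Gamma(f_1,f_2)\,Df_3,\qquad\Gamma(f_3,\Gamma(f_1,f_2)).
\]
Then
\[
\|\mathcal M(f_1,f_2,f_3)\|_{H^{s-1}}\aleq\sum_{j=1}^3\|f_j\|_{H^s}\prod_{l\ne j}\|f_l\|_B .
\]
\end{proposition}

\begin{proof}
We estimate $\mathcal M(P_{N_1}f_1,P_{N_2}f_2,P_{N_3}f_3)$ in $L^2$, with the factor of highest frequency in $L^2$ and the other two in $L^\infty$. By symmetry let $N_1\ge N_2$. Lemma~\ref{la:dyadic} gives the constant $\omega(N_1,N_2)N_3$ for the first two operators and $\omega(N_1,N_2)\,\omega(N_1,N_3)$ for the third.

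If $N_3\ge N_1$, both constants are at most $N_3\,\omega(N_1,N_2)$. If $N_3<N_1$, both are at most
\[
N_1^{1/2}(N_2N_3)^{3/4}\le N_1\,\omega(N_2,N_3).
\]
So in all cases the constant is $\aleq N\omega(N',N'')$, where $N$ is the highest frequency and $N',N''$ are the other two.

For $N'\le N''$ we have $\omega(N',N'')=(N'N'')^{1/2}(N'/N'')^{1/4}$. Schur's test therefore gives
\[
\sum_{N',N''}\omega(N',N'')\|P_{N'}f\|_{L^\infty}\|P_{N''}g\|_{L^\infty}\aleq\|f\|_B\|g\|_B .
\]
Let $F_N$ be the sum of all terms with highest frequency $N$. Its Fourier support lies in $\{|\xi|\aleq N\}$, and
\[
\|F_N\|_{L^2}\aleq N\sum_j\|P_Nf_j\|_{L^2}\prod_{l\ne j}\|f_l\|_B .
\]
Since $s-1>0$, we have $\|\sum_NF_N\|_{H^{s-1}}^2\aleq\sum_NN^{2(s-1)}\|F_N\|_{L^2}^2$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:threshold}(i)]
Let $\mathcal X$ and $\mathcal Y$ be the spaces of Proposition~\ref{pr:KS}. Since $s\ge\frac54$, Minkowski's inequality and the Strichartz estimate \eqref{eq:strichartz} give
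\[
\|f\|_{L^4_tB}^2\le\sum_NN\|P_Nf\|^2_{L^4_tL^\infty_x}\aleq\sum_NN^{\frac52-2s}\|P_Nf\|_{\mathcal X}^2\aleq\|f\|_{\mathcal X}^2 .
\]
Also $\mathcal X\subset L^\infty_tH^s$. By Proposition~\ref{pr:trilinear}, the terms of $R$ are therefore bounded trilinear maps from $\mathcal X$ to $L^2_tH^{s-1}$. The latter space is contained in $\mathcal Y$, and it is preserved under multiplication by elements of $L^\infty_tH^s$ because $s>1$. The first term in \eqref{eq:wave} is covered by \eqref{eq:null}. So the right-hand side of \eqref{eq:wave} is a finite sum of bounded multilinear maps from $\mathcal X$ to $\mathcal Y$, evaluated at $u-e$.

By \eqref{eq:linear} and the contraction principle, the equation in \eqref{eq:wave} can be solved for all data $(u-e,\partial_tu)(0)$ in a given ball of $H^s\times H^{s-1}$, on an interval $[0,T]$ that depends only on $s$ and the radius. The solution map is Lipschitz and smooth, and it commutes with translations in $x$. Smooth data depend smoothly on a translation parameter, and hence so do their solutions. Thus smooth data give smooth solutions on all of $[0,T]$.

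The map $u_0\mapsto u_0\wedge Du_0$ is Lipschitz from bounded subsets of $H^s_e$ to $H^{s-1}$. For smooth $u_0$, Lemma~\ref{la:back} shows that the solution of \eqref{eq:wave} is a half-wave map. Smooth maps are dense in $H^s_e$, since for $s>1$ we can cut off, mollify and project to the sphere. The constraint and equation \eqref{eq:hwm} pass to the limit.

It remains to prove uniqueness. For $k\ge3$ the space $H^{k-1}$ is an algebra and $H^k\subset B$. So the nonlinearity in \eqref{eq:wave} is Lipschitz from bounded subsets of $H^k\times H^{k-1}$ to $H^{k-1}$. Smooth half-wave maps solve \eqref{eq:wave}, and are therefore unique by Lemma~\ref{la:stability}.
\end{proof}

\section{Generic growth}\label{s:generic}

\begin{proof}[Proof of Corollary~\ref{co:generic}]
By Theorem~\ref{th:threshold}(i), a solution in $H^k_e$ continues as long as its $H^k$-norm is bounded, and it stays smooth if it starts smooth. As we have just seen, Lemma~\ref{la:stability} applies to \eqref{eq:wave} in $H^k\times H^{k-1}$. In particular, the data whose solution exists on a given interval $[0,T]$ form an open set, on which the solution depends continuously on the data.

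For $K\in\mathbb N$ let $\mathcal G_K$ be the set of data whose solution is global and satisfies $\sup_{t\ge0}\|u(t)\|_{\dot H^s}\le K$. We show that $\mathcal G_K$ is nowhere dense.

Let $u_0\in\mathcal G_K$ and $\eps>0$. By Theorem~\ref{th:instab} there is a smooth solution $z$ on some interval $[0,T]$ with
\[
\|z(0)-e\|_{H^k}<\eps,\qquad\|z(T)\|_{\dot H^s}>2K+2 .
\]
By density and continuous dependence there is a smooth solution $\tilde u$ on $[0,T]$ with
\[
\|\tilde u(0)-u_0\|_{H^k}<\eps,\qquad\|\tilde u(T)\|_{\dot H^s}<K+1 .
\]
Both $z(0)$ and $\tilde u(0)$ can be taken equal to $e$ outside a compact set. Set
\[
h_j(t,x):=\tilde u(t,x)+z(t,x_1-j,x_2)-e .
\]
For large $j$ the map $h_j(0)$ takes values in $\Sp^2$, and $\|h_j(0)-u_0\|_{H^k}<2\eps$.

The function $h_j$ solves \eqref{eq:wave}, including the condition on the initial velocity, up to multilinear terms that involve both $\tilde u-e$ and the translate of $z-e$. These terms are built from products, derivatives and $D$. If two functions lie in every $H^m$, then the product of one with a translate of the other tends to zero in every $H^m$ as the translation tends to infinity. Hence the errors tend to zero in every $H^m$, and by compactness they do so uniformly on $[0,T]$.

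By Lemma~\ref{la:stability}, for large $j$ the half-wave map with data $h_j(0)$ exists on $[0,T]$ and differs from $h_j$ by $o(1)$ in $H^k$. Its $\dot H^s$-norm at time $T$ therefore exceeds $K$. The same holds for all nearby data. So every neighborhood of $u_0$ contains an open set disjoint from $\mathcal G_K$, and $\bigcup_K\mathcal G_K$ is meagre. The last assertion of the corollary follows by taking $s=k$.
\end{proof}

\section{Standard estimates}\label{s:tools}

The first tool is Calder\'on's commutator estimate \cite{Ca}, see also \cite[Theorem 6.1]{LS}:
\begin{equation}\label{eq:calderon}
\|[D,f]g\|_{L^2}\aleq\|\nabla f\|_{L^\infty}\|g\|_{L^2}.
\end{equation}

The second is the usual consequence of Picard iteration and Gronwall's inequality.

\begin{lemma}\label{la:stability}
Let $S(t)$ be a strongly continuous group on a Banach space $Z$, and let $F:Z\to Z$ be Lipschitz on bounded sets. Continuous solutions of
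\[
z(t)=S(t)z_0+\int_0^tS(t-\sigma)F(z(\sigma))\,d\sigma
\]
are unique. Suppose that $\tilde z\in C([0,T];Z)$ satisfies this equation up to an error of norm at most $r$ at each time. If $r\le r_0$, then $z$ exists on $[0,T]$ and $\sup\|z-\tilde z\|\le Cr$. Here $r_0>0$ and $C$ depend only on $T$ and on upper bounds for $\|S(t)\|$, for $\|\tilde z(t)\|$, and for the Lipschitz constant of $F$ on the ball of radius $\sup\|\tilde z\|+1$.
\end{lemma}

The third collects the estimates behind the local theory of wave maps, which goes back to Klainerman and Machedon. Proofs can be found in \cite{KSe} and, for \eqref{eq:linear}, in \cite{Se}. For functions on $\R^{1+2}$ put
\[
\|f\|_{s,\theta}:=\big\|\langle\xi\rangle^s\langle|\tau|-|\xi|\rangle^\theta\hat f(\tau,\xi)\big\|_{L^2}.
\]

\begin{proposition}\label{pr:KS}
For $s>1$ there are $\theta\in(\frac12,1)$ and $\nu\in(0,1-\theta)$ such that the spaces with norms
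\[
\|f\|_{\mathcal X}=\|f\|_{s,\theta}+\|\partial_tf\|_{s-1,\theta},\qquad\|F\|_{\mathcal Y}=\|F\|_{s-1,\theta+\nu-1}
\]
have the following properties. The space $\mathcal X$ embeds into $C_b(\R;H^s)\cap C^1_b(\R;H^{s-1})$, and
\begin{equation}\label{eq:strichartz}
\|P_Nf\|_{L^4_tL^\infty_x}\aleq N^{\frac34-s}\|P_Nf\|_{\mathcal X},
\end{equation}
\begin{equation}\label{eq:null}
\|\nabla f\cdot\nabla g-\partial_tf\,\partial_tg\|_{\mathcal Y}\aleq\|f\|_{\mathcal X}\|g\|_{\mathcal X},\qquad
\|fF\|_{\mathcal Y}\aleq\|f\|_{\mathcal X}\|F\|_{\mathcal Y}.
\end{equation}
For $0<T<1$, the solution of $\Box f=F$ on $[0,T]$ with data $(f_0,f_1)$ has an extension to $\R^{1+2}$ with
\begin{equation}\label{eq:linear}
\|f\|_{\mathcal X}\le C\big(\|f_0\|_{H^s}+\|f_1\|_{H^{s-1}}\big)+c(T)\|F\|_{\mathcal Y},\qquad\lim_{T\to0}c(T)=0 .
\end{equation}
The extension is linear in $(f_0,f_1,F)$ and commutes with translations in $x$.
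\end{proposition}

Estimate \eqref{eq:strichartz} is the frequency-localized Strichartz inequality for the admissible pair $(4,\infty)$, see \cite{KT}. It carries over from free waves to $\mathcal X$ because $\theta>\frac12$.

\end{document}
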